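\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\def\R{\mathbb R}\def\S{\mathbb S}\def\T{\mathbb T}
\def\F{\mathcal F}\def\E{\mathcal E}\def\SS{\mathcal S}
\def\O{\mathcal O}\def\RR{\mathcal R}\def\p{\mathbf p}
\def\dx{\partial_x}\def\dy{\partial_y}\def\dt{\partial_t}
\def\eps{\epsilon}\def\vv{\langle v\rangle}

\begin{document}

\title{Magnetohydrodynamic Shock Profiles of Arbitrary Strength for the One-Dimensional Vlasov-Maxwell-Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The structure of shock waves is studied for the two-species Vlasov-Maxwell-Boltzmann (VMB) system with hard sphere collisions, with no smallness assumption. We prove that every fast, slow, switch-on and switch-off magnetohydrodynamic shock that moves slower than light has a kinetic profile. The profile is a positive, continuous traveling wave with Gaussian decay in velocity. The strength of the shock and the size and angle of the magnetic field are arbitrary. We also obtain profiles for an open set of intermediate shocks, across which the transverse magnetic field changes sign. The proof combines a linking argument for the entropy flux with pointwise bounds in a slab which are independent of its length. These bounds allow for particles that are turned back or trapped by the Lorentz force.
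\end{abstract}

\tableofcontents

\section{Introduction}

The Vlasov-Maxwell-Boltzmann (VMB) system governs a dilute plasma whose particles collide and move in the electromagnetic field that they generate. For two species of equal masses and opposite charges in one space dimension, it reads
\begin{equation}\label{VMB}
\left\{\begin{aligned}
&\dt F_\pm+v_1\dx F_\pm\pm(E+v\times B)\cdot\nabla_vF_\pm=Q(F_\pm,F_++F_-),\\
&\dt E_1=-j_1,\quad \dx E_1=\int(F_+-F_-)dv,\quad j_i=\int v_i(F_+-F_-)dv,\\
&\dt E_2=-\dx B_3-j_2,\quad \dt E_3=\dx B_2-j_3,\\
&\dt B_2=\dx E_3,\quad \dt B_3=-\dx E_2,\quad B_1\equiv{\rm const}.
\end{aligned}\right.
\end{equation}
Here $x\in\R$, $v\in\R^3$, and the speed of light is one. The hard sphere collision operator is
$$
Q(f,g)=2\pi\int_{\R^3}\int_{\S^2}|z|\,(f'g'_*-fg_*)\,d\sigma dv_*,\qquad
z=v-v_*,\quad v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma,
$$
where $d\sigma$ is the uniform probability measure, $f'=f(v')$, $g_*=g(v_*)$ and $g'_*=g(v'_*)$. We write $Q^+$ for its gain term.

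The theory of the VMB system near a constant equilibrium is well developed, cf. \cite{Guo,Strain,DS,LYZ1}. For \eqref{VMB} with $B_1=0$, Li, Yang and Zhong \cite{LYZ2} found the Green's function and showed that small perturbations propagate along sound, diffusion and light waves. At finite amplitude the sound waves become magnetosonic waves and steepen into shocks. This raises the question whether the kinetic system resolves the shocks of magnetohydrodynamics (MHD) into traveling waves.

For the fluid equations with viscosity and resistivity, the question was formulated by Germain \cite{Germain}. Profiles of fast and slow shocks of any strength were obtained by Conley and Smoller \cite{CS}, see also \cite{Hes}. Profiles of intermediate shocks were constructed in \cite{FS}; their physical relevance has long been debated, cf. \cite{FK}. On the kinetic side, weak shock profiles are known for the Boltzmann equation \cite{CN,LY,MZ}, for mixtures \cite{DLZ} and for the Landau equation \cite{ABN}. The stability of weak profiles with zero field in the bipolar Vlasov-Poisson-Boltzmann system was proved in \cite{LWYZ}. Large shocks have been treated for simplified collision models, cf. \cite{Caf,Golse} and the survey of the literature in \cite{DLZ}. We know of no earlier construction of a profile for \eqref{VMB} that carries a magnetic field. In this paper, we construct such profiles for shocks of any strength.

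Fix a speed $s\in(-1,1)$ and put $\kappa=1-s^2$. For a function $f$ of $v$, set
$$
\tilde f(v)=f(v_1,v_2,-v_3),\qquad \bar f=\tfrac12(f+\tilde f).
$$
We look for solutions of the form
\begin{equation}\label{ansatz}
\begin{gathered}
F_+=\tfrac12f(x-st,v-s\mathbf e_1),\qquad F_-=\tfrac12\tilde f(x-st,v-s\mathbf e_1),\\
B=(B_1,b,0),\qquad E=(0,0,E_0-sb),\qquad b=b(x-st),
\end{gathered}
\end{equation}
with $E_0$ constant. The charge density, $j_1$ and $j_2$ then vanish, and \eqref{VMB} reduces to
\begin{equation}\label{TW}
\T f:=v_1\dx f+\F\cdot\nabla_vf=Q(f,\bar f),\qquad \kappa\,\dx b=j:=\int v_3f\,dv,
\end{equation}
where
$$
\F=(-v_3b,\ v_3B_1,\ E_0+v_1b-v_2B_1).
$$

A \emph{state} is a vector $U=(\rho,u_1,u_2,T,b)$ with $\rho,u_1,T>0$. Its Maxwellian is
$$
M_U=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T},\qquad u=(u_1,u_2,0).
$$
A \emph{shock} is a pair of states $(U^l,U^r)$ with $u_1^l>u_1^r$ for which the quantities
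\begin{equation}\label{RH}
\begin{gathered}
m=\rho u_1,\qquad P=\rho u_1^2+\rho T+\tfrac\kappa2b^2,\qquad P'=mu_2-\kappa B_1b,\\
E_0=B_1u_2-u_1b,\qquad \E=\tfrac m2(|u|^2+5T)-\kappa E_0b
\end{gathered}
\end{equation}
take the same values on both sides. For $s=0$, these are the jump conditions of ideal MHD for a monatomic gas, written in the plane of the shock. The factor $\kappa$ accounts for the displacement current. Put $u_A=\kappa B_1^2/m$, so that $u_1=u_A$ means that the normal flow is Alfv\'enic. As usual, a shock is called
\begin{itemize}
\item \emph{fast} if $u_1^r>u_A$, and \emph{slow} if $u_1^l<u_A$;
\item \emph{switch-on} if $u_1^r=u_A$ and $b^r\ne0$, and \emph{switch-off} if $u_1^l=u_A$ and $b^l\neq0$;
\item \emph{intermediate} if $u_1^l>u_A>u_1^r$ and $b^lb^r<0$.
\end{itemize}
When $B_1=0$, as in \cite{LYZ2}, every shock is fast.

\medskip
\noindent\textbf{Notations:} We write $\vv=(1+|v|^2)^{1/2}$. Integrals with no indicated variable are over the velocities, and $\|\cdot\|_p$ is the norm of $L^p(\R^3_v)$. The letters $c,C$ denote positive constants. We set
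$$
\psi=(1,v_1,v_2,\tfrac12|v|^2),\qquad \nu=\nu(f)=2\pi\int|v-v_*|\bar f_*,\qquad \SS(f)=\int v_1(f\log f-f).
$$

The first result gives profiles for all shocks of the first four types.

\begin{thm}\label{thm1}
Let $|s|<1$ and $B_1\in\R$, and let $(U^l,U^r)$ be a fast, slow, switch-on or switch-off shock. Then \eqref{TW} has a solution $(f,b)$ on $\R$ such that $b\in C^1(\R)$, and $f$ is continuous on $\R\times\R^3$ and $C^1$ along the characteristics of $\T$. There are $A,a>0$ such that
\begin{equation}\label{main1}
0<f(x,v)\le Ae^{-2a|v|^2},
\end{equation}
and
\begin{equation}\label{main2}
\begin{aligned}
&\sup_ve^{a|v|^2}|f(x,v)-M_{U^l}(v)|+|b(x)-b^l|\to0,&&x\to-\infty,\\
&\sup_ve^{a|v|^2}|f(x,v)-M_{U^r}(v)|+|b(x)-b^r|\to0,&&x\to+\infty.
\end{aligned}
\end{equation}
Thus \eqref{ansatz} is a traveling wave of the VMB system \eqref{VMB} connecting the two states.
\end{thm}

The density, temperature and field are arbitrary, so no relation between the mean free path, the skin depth and the Larmor radius is assumed. In a switch-on shock $b^l=0$, and the transverse field is created by the current inside the layer. The second result concerns shocks which violate the Lax condition of ideal MHD.

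\begin{thm}\label{thm2}
The conclusion of Theorem \ref{thm1} holds for every shock whose data $(U^l,U^r,s,B_1)$ are close enough to those of a given switch-on or switch-off shock. Each such neighborhood contains intermediate shocks.
\end{thm}

We do not address uniqueness, stability or the rate in \eqref{main2}. The equality of the masses is used in \eqref{ansatz}.

The main ideas are as follows. As in the fluid theory \cite{Germain,CS}, the entropy flux $\SS$ is monotone in $x$, and the end states are its critical points when the other fluxes are fixed. In the kinetic setting, $\SS$ is convex in the part of $f$ with $v_1>0$ and concave in the part with $v_1<0$. Moreover, \eqref{TW} defines no flow in $x$ to which the Conley index could be applied. We therefore solve \eqref{TW} in a slab $[-L,L]$ with Maxwellian inflow. A relative entropy identity, familiar from half-space problems \cite{BGH}, traps $\SS$ between the values of an explicit function $\Psi$ at the two boundary states. We let these states vary in two linked families of total dimension six. They are determined by the four flux conditions, the boundary value of $b$, and a condition on $\SS$ at $x=0$ which keeps the shock in the middle of the slab. The degree of this problem can be computed at $L=0$.

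The main difficulty is to bound the solutions independently of $L$. The conservation laws control only $\int v_1^2f$, which says nothing about particles with $v_1\approx0$. These particles may be trapped by the Lorentz force, and might form cold dense layers drifting across the field. We proceed in three steps. First, we prove a Povzner type inequality \cite{Pov} for a weight with a cusp on $\{v_1=0\}$, which bounds all moments in the mass coordinate. Second, we show that cold layers contain little mass. Here Ohm's law forces the electric field seen by a dense layer to vanish, and the energy flux forbids this. The use of the mass coordinate, and of the entropy dissipation to control grazing particles, goes back to \cite{AN,Cer}; see also \cite{Zhu}. Third, we prove a scale-invariant mean value inequality which shows that a very cold layer must contain a fixed amount of mass. It rests on Busemann's intersection inequality and on a pair of multipliers adapted to the gyration of the particles.

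The paper is organized as follows. Section \ref{sec2} describes the equilibria and constructs the boundary states. Section \ref{sec3} collects estimates on the gain term and on the transport operator. The a priori estimates are proved in Section \ref{sec4}. In Section \ref{sec5}, we solve the slab problem and prove Theorems \ref{thm1} and \ref{thm2}.

\section{Analysis of the equilibria}\label{sec2}

A translation of $v_2$ preserves the form of \eqref{TW}, with a new value of $E_0$. We use it to make $P'=0$. The remaining parameters are $\p=(m,P,\E,E_0,B_1,\kappa)$. A state satisfying \eqref{RH} for given $\p$ is called a \emph{rest state}. The rotation $(v_2,v_3,b,E_0)\mapsto-(v_2,v_3,b,E_0)$ also preserves \eqref{TW}. In the switch cases, we use it to make $b>0$ at the end state with $u_1=u_A$.

\subsection{The entropy function}

Write $\log M_U=\lambda\cdot\psi$ with $\lambda\in\R^4$, and set
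$$
J(b)=\big(m,\ P-\tfrac\kappa2b^2,\ \kappa B_1b,\ \E+\kappa E_0b\big),\qquad \Psi(U)=\lambda\cdot J(b)-\rho u_1 .
$$
For any $f\ge0$ and any state $U$,
\begin{equation}\label{rel}
\SS(f)=\Psi(U)+\lambda\cdot\Big(\int v_1\psi f-J(b)\Big)+\int v_1\Big(f\log\frac f{M_U}-f+M_U\Big),
\end{equation}
and the last bracket is nonnegative. In particular, $\SS(M_U)=\Psi(U)$ for a rest state.

For $\tau>0$ and $b\in\R$, define
$$
W=\E-P\tau+\tfrac m2\tau^2+\kappa E_0b+\tfrac\kappa2(\tau-u_A)b^2,\qquad \Sigma(\tau,b)=\tau^{2/3}W.
$$
If $\Sigma>0$ and $\alpha\in\R^3$, let $U(\tau,b,\alpha)$ be the state with
$$
u_1=\tau,\qquad \rho=\frac m\tau e^{\alpha_1},\qquad T=\frac{2W}{3m}e^{\alpha_3},\qquad u_2=\frac{\kappa B_1b}m+\alpha_2\sqrt T .
$$
These are smooth coordinates on an open set of states, in which
\begin{equation}\label{Psi}
\Psi={\rm const}-\tfrac32m\log\Sigma-m\Big[(e^{\alpha_1}-1-\alpha_1)+\tfrac12\alpha_2^2+\tfrac32(e^{-\alpha_3}-1+\alpha_3)\Big].
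\end{equation}
Put $b_*(\tau)=-E_0/(\tau-u_A)$, with $b_*\equiv0$ if $E_0=0$, and $\Sigma_*(\tau)=\Sigma(\tau,b_*(\tau))$. Then
\begin{equation}\label{split}
\Sigma=\Sigma_*(\tau)+\tfrac\kappa2\tau^{2/3}(\tau-u_A)(b-b_*(\tau))^2 .
\end{equation}
The superscripts $l,r$ denote values at the end states of a shock.

\begin{lem}\label{rest}
(1) The rest states are the states $U(\tau,b,0)$ with $\nabla\Sigma=0$. There are finitely many of them. Of two rest states, one with smaller $\tau$ has larger $\Sigma$.

(2) Let $(U^l,U^r)$ be as in Theorem \ref{thm1}. Both end states are nondegenerate critical points of $\Sigma$, and $\Sigma_*'<0$ on $(\tau^r,\tau^l)$. There is no other rest state with $\Psi^r\le\Psi\le\Psi^l$, except in the switch cases, where the image under $b\mapsto-b$ of the end state with $\tau=u_A$ is one.
\end{lem}

\begin{proof}
With $p=\rho T$, the conditions \eqref{RH} read $\alpha=0$, $\partial_bW=0$ and $\partial_\tau W=-p$. Since $W=\frac32p\tau$ when $\alpha=0$, this gives the first claim. The function $g=\tau^{1/3}\Sigma_*'$ satisfies
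$$
g''=\frac83m+\frac{\kappa E_0^2(\tau+8u_A)}{3(\tau-u_A)^4}>0 .
$$
So there are at most two rest states on each side of $u_A$. A rest state with $\tau=u_A$ requires $E_0=0$ and $\Sigma_*'(u_A)=-\frac\kappa2u_A^{2/3}b^2$, so there are at most two of these.

Let $[\,\cdot\,]$ denote the jump from a rest state $1$ to a rest state $2$. The trapezoidal rule for the cubic polynomial $W$ gives
$$
[W]=-\tfrac12(p_1+p_2)[\tau]-\tfrac\kappa4[\tau][b]^2 .
$$
If $r=\tau_1/\tau_2>1$, it follows that $p_2(4-r)\ge p_1(4r-1)$. Thus $r<4$ and $p_2/p_1\ge(4r-1)/(4-r)>r^{5/3}$. The last inequality holds because
$$
\frac d{dr}\log\frac{4r-1}{(4-r)r^{5/3}}=\frac{20(r-1)^2}{3r(4r-1)(4-r)}>0 .
$$
As $\Sigma=\frac32p\tau^{5/3}$, this proves (1).

For (2), note that $g$ is strictly convex on $(u_A,\infty)$ in the fast case, on $(0,u_A)$ in the slow case, and on $(0,\infty)$ in the switch cases. It vanishes at an end state with $\tau\ne u_A$ and is negative at one with $\tau=u_A$. Hence $g<0$ on $(\tau^r,\tau^l)$, its zeros are simple, and $g>0$ beyond each zero within the interval of convexity. Nondegeneracy follows from \eqref{split} if $\tau\neq u_A$, and from $\Sigma_{bb}=0\ne\Sigma_{\tau b}$ if $\tau=u_A$. By (1) and \eqref{Psi}, a rest state with $\Psi^r\le\Psi\le\Psi^l$ has $\tau^r\le\tau\le\tau^l$, and the last claim follows.
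\end{proof}

\subsection{Linked families of boundary states}

Fix a shock as in Theorem \ref{thm1}. We call the fast and switch-on shocks case (F), and the slow and switch-off shocks case (S). Given states $U^\pm$, with Maxwellians $M^\pm$, and a number $\gamma$, set
$$
f^0=M^-1_{\{v_1>0\}}+M^+1_{\{v_1<0\}},\qquad
G_0=\Big(\int v_1\psi f^0-J(b^-),\ b^--b^+,\ \SS(f^0)-\gamma\Big)\in\R^6 .
$$

\begin{lem}\label{link}
There are a bounded open set $\O\subset\R^6$ and states $U^\pm(\xi)$, continuous in $\xi\in\overline\O$, with the following properties. In (b) and (c), $\gamma\in(\Psi^r,\Psi^l)$ is any number close enough to $\Psi^r$ in case (F), and to $\Psi^l$ in case (S).

(a) $\Psi(U^-)\le\Psi^l$ and $\Psi(U^+)\ge\Psi^r$ on $\overline\O$.

(b) The inequalities $\Psi(U^-)\ge\gamma\ge\Psi(U^+)$ hold at no point of $\partial\O$.

(c) The Brouwer degree $\deg(G_0,\O,0)$ is $\pm1$.

(d) $b^+\ge0$ in the switch-on case, and $b^-\ge0$ in the switch-off case.
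\end{lem}

\begin{proof}
We construct a path $\Gamma$ and an open set $\RR$ in the $(\tau,b)$ plane, using the signs of $g$ found above. In the switch cases, let $b_A>0$ be the field at the end state with $\tau=u_A$, and note that $\partial_\tau\Sigma(u_A,2b_A)>0$.

In case (F), $\Gamma$ follows $b=b_*(\tau)$ from $\tau^l$ down to $\tau^r$. For a fast shock, it continues a little further on this curve. For a switch-on shock, it runs from $(u_A,0)$ to $(u_A,2b_A)$, where $\Sigma$ is constant, and then lowers $\tau$ a little. Thus $0<\Sigma\le\Sigma^r$ on $\Gamma$, and $\Sigma<\Sigma^r$ at both of its ends. Let
$$
\RR=\{\tau^r<\tau<K,\ |b-b_*(\tau)|<K^2\}.
$$
Then $\Sigma\ge\Sigma^l$ on $\overline\RR$ by \eqref{split}. We have $\Sigma_*(\tau)\ge\Sigma^r-C(\tau-u_A)$ for $\tau\ge\tau^r$, and $\Sigma_*\to\infty$ as $\tau\to\infty$. So $\Sigma\ge\Sigma^r$ on $\partial\RR$ if $K$ is large.

In case (S), $\Gamma$ follows $b=b_*(\tau)$ from $\tau^r$ up to $\tau^l$. It is continued in the same way, with $\tau$ now increasing. Thus $\Sigma\ge\Sigma^l$ on $\Gamma$, and $\Sigma>\Sigma^l$ at both of its ends. Let
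$$
\RR=\{0<\tau<\tau^l,\ |b-b_*(\tau)|<K,\ \Sigma>\Sigma^l/2\}.
$$
Here $\Sigma\le\Sigma_*\le\Sigma^r$, and $\Sigma_*\to0$ as $\tau\to0$, so $\tau$ is bounded below on $\RR$. Since $\Sigma_*(\tau)\le\Sigma^l+C(u_A-\tau)$ there, $\Sigma\le\Sigma^l$ on $\partial\RR$ if $K$ is large.

Set $U^-=U(\tau^-,b^-,\alpha)$ and $U^+=U(\tau^+,b^+,0)$. In case (F), let $(\tau^-,b^-)$ range over $\RR$ and $(\tau^+,b^+)$ over $\Gamma$. In case (S), interchange $\RR$ and $\Gamma$. Let $\alpha$ range over a ball so large that $\Psi(U^-)\le\Psi^r$ on its boundary. The product of the three parameter sets is $\O$, and (a), (b) and (d) follow from \eqref{Psi}.

To prove (c), call the first component of $G_0$ by the name $G'$. If $b^-=b^+$, then \eqref{rel} gives
\begin{equation}\label{two}
\Psi(U^-)+\lambda^-\cdot G'\ \ge\ \SS(f^0)\ \ge\ \Psi(U^+)+\lambda^+\cdot G'.
\end{equation}
Deform the last component of $G_0$ linearly to $\Psi(U^+)-\gamma$. Then deform $G'$ linearly to $\lambda^--\lambda^+$. At any zero of the first homotopy $G'=0$, and at any zero of the second $(\lambda^--\lambda^+)\cdot G'\le0$. In both cases, \eqref{two} yields $\Psi(U^-)\ge\gamma\ge\Psi(U^+)$, so that the zero is not on $\partial\O$.

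The final map vanishes if and only if $U^-=U^+$ and $\Psi(U^+)=\gamma$. This happens at exactly one point, where $\alpha=0$, $b=b_*(\tau)$ and $\tau^r<\tau<\tau^l$. There the two families meet transversally along $\Gamma$, and $\Sigma_*'\ne0$. The zero is therefore nondegenerate, which proves (c).
\end{proof}

We will also vary $\p$ while keeping the families $U^\pm(\xi)$ fixed. For fixed $\gamma$, properties (b) and (c) persist for $\p$ near its original value $\p_0$. Property (a) holds up to an error which tends to zero as $\p\to\p_0$.

\section{The gain term and the transport operator}\label{sec3}

Recall that $Q^+(f,g)=Q^+(g,f)$ for hard spheres. Carleman's representation \cite{Car} is
\begin{equation}\label{Carl}
Q^+(f,g)(v)=\int_{\S^2}G_{f,v}(\omega)\int_{\omega^\perp}g(v+w)\,dw\,d\omega,\qquad G_{f,v}(\omega)=\int_\R|r|f(v+r\omega)dr,
\end{equation}
where $d\omega$ is the surface measure. We use Busemann's intersection inequality, in its version for bounded Borel sets $K\subset\R^3$ (cf. \cite{Bus,Gar}):
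\begin{equation}\label{Bus}
\int_{\S^2}|K\cap\omega^\perp|^3d\omega\le C|K|^2 .
\end{equation}
It extends to all Borel sets by monotone convergence. For $f\ge0$, set $[f]=\int_0^\infty|\{f>t\}|^{2/3}dt$. Splitting this integral at $t_0$ and using Chebyshev's inequality, we get
\begin{equation}\label{Lor}
[f]\le C\|f\|_1^{2/3}t_0^{1/3}\quad\text{if}\quad t_0=\|f\|_\infty\quad\text{or}\quad t_0^4=\|f\|_5^5/\|f\|_1 .
\end{equation}
Parts (2) and (3) of the next lemma are variants of classical facts, cf. \cite{Lions,Car,Zhu}.

\begin{lem}\label{gain}
(1) $Q^+(f,g)(v)\le C[f][g]$ for all $v$ and all $f,g\geq0$.

(2) Give the set $\{0\le f\le Ae^{-a|v|^2}\}$ the weak-$*$ topology, in which it is compact and metrizable. The map $f\mapsto(Q^+(f,\bar f),\nu(f)/\vv,j)$ is continuous from this set to $C_0(\R^3)\times C_b(\R^3)\times\R$.

(3) Given $k\ge5$ and $A,\rho_1>0$, there is $R_0$ such that, if $0\le f\le A|v|^{-k}$ and $\int f\le\rho_1$, then
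$$
Q^+(f,\bar f)(v)\le50k^{-1}\rho_1A|v|^{1-k},\qquad|v|\ge R_0 .
$$
\end{lem}

\begin{proof}
(1) If $f=1_K$, then $G_{f,v}^{3/2}\le C\int r^2f(v+r\omega)dr$, so that $\|G_{f,v}\|_{L^{3/2}(\S^2)}\le C|K|^{2/3}$. H\"older's inequality and \eqref{Bus} give the claim for indicator functions. The general case follows by the layer cake formula.

(2) The inner integral in \eqref{Carl} is half of the integral of $G_{g,v}$ over the great circle orthogonal to $\omega$. Integration over great circles is a compact operator on $L^2(\S^2)$, since its eigenvalues $2\pi P_n(0)$ tend to zero. If $f_n\to f$ weakly-$*$ and $v_n\to v$, then $G_{f_n,v_n}\to G_{f,v}$ weakly in $L^2(\S^2)$. Hence $Q^+(f_n,\bar f_n)\to Q^+(f,\bar f)$ locally uniformly, and we also have $Q^+\le C\vv e^{-a|v|^2}$. For $\nu$, note that the functions $v_*\mapsto|v-v_*|/\vv$ form a precompact subset of $L^1(e^{-a|v_*|^2}dv_*)$.

(3) Write $f=f^\flat+f^\sharp$, where $f^\flat$ is the restriction of $f$ to the ball of radius $|v|^{1/2}$. By \eqref{Carl},
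$$
Q^+(f^\flat,g)(v)=2\int\frac{f^\flat(v')}{|v'-v|}\int_{(v'-v)^\perp}g(v+w)\,dw\,dv'.
$$
The plane of integration is at distance at least $|v|-2|v|^{1/2}$ from the origin. So for $g\le A|\cdot|^{-k}$ and $|v|\to\infty$, this term is at most $(4\pi+o(1))(k-2)^{-1}\rho_1A|v|^{1-k}$. This bounds the two terms containing $f^\flat$ or $\bar f^\flat$. In $Q^+(f^\sharp,\bar f^\sharp)(v)$, one of $v',v'_*$ has modulus at least $|v|/2$. Since $[\,|\cdot|^{-k}1_{\{|\cdot|>r\}}]\le Cr^{2-k}$, part (1) bounds this term by $CA^2|v|^{3(2-k)/2}=o(|v|^{1-k})$.
\end{proof}

Next, we consider the linear equation $\T f+\nu f=q$ on a closed interval $I$. The inflow data are $M^-$ at the left end and $M^+$ at the right end, when these ends are finite. Assume that $b$ is bounded and Lipschitz, that $q$ and $\nu$ are continuous, and that $q$ is bounded and $0<c\le\nu\le C\vv$. We extend the coefficients to $x\in\R$ by their values at the ends of $I$. Let $(x_t,v_t)$ be the backward characteristic from $(x,v)$, and let $t_b\in[0,\infty]$ be its exit time from $I$. By the solution we mean
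\begin{equation}\label{Duh}
f(x,v)=e^{-\int_0^{t_b}\nu}M^\pm(v_{t_b})+\int_0^{t_b}e^{-\int_0^t\nu}q(x_t,v_t)\,dt,
\end{equation}
where the first term is absent if $t_b=\infty$. If $I$ is a point, then $f=f^0$ a.e.

\begin{lem}\label{lin}
Consider a sequence of such problems with uniform bounds. Suppose that the intervals, the parameters and the boundary states converge, and that $b_n,q_n,\nu_n$ converge locally uniformly. If $I_n\ni x_n\to x$, then $f_n(x_n,v)\to f(x,v)$ for a.e. $v$. If the limit interval is a point, the convergence of $q_n,\nu_n$ is not needed. If it is $\R$, then $f$ is continuous and $f_n\to f$ locally uniformly.
\end{lem}

\begin{proof}
The characteristics converge on bounded time intervals. The exit times converge unless the limit characteristic meets the two-dimensional set $\partial I\times\{v_1=0\}$. The points with this property form a null subset of $\R^4$ which is invariant under the flow. The flow is transversal to $\{x\}\times\{v_1\ne0\}$, so the section of this set at every $x$ is null. Since $\nu_n\ge c$, we can pass to the limit in \eqref{Duh}. The exit times tend to zero for $v_1\neq0$ if the limit interval is a point, and to infinity locally uniformly if it is $\R$.
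\end{proof}

Suppose that $f$ and $q$ have Gaussian decay in $v$. By Lemma \ref{lin}, $f$ is continuous from $I$ to $L^1_v$. The field $(v_1,\F)$ is locally Lipschitz and divergence free. Hence, for $\beta\in C^1$ with $\beta(0)=0$ and for locally Lipschitz $\phi(v)$ with polynomially bounded gradient,
\begin{equation}\label{chain}
\dx\int v_1\phi\,\beta(f)=\int\phi\,\beta'(f)(q-\nu f)+\int\dot\phi\,\beta(f),\qquad\dot\phi:=\F\cdot\nabla_v\phi .
\end{equation}

\section{A priori estimates}\label{sec4}

A \emph{slab solution} on $[-L,L]$, $L>0$, is a pair $(f,b)$ with the following properties. The function $f\ge0$ has some Gaussian upper bound. It is given by \eqref{Duh} with $q=Q^+(f,\bar f)$ and $\nu=\nu(f)$, which are continuous, and $\inf\nu>0$. Moreover,
\begin{equation}\label{bc}
\kappa\dx b=j,\qquad b(\pm L)=b^\pm,\qquad\int v_1\psi f(-L)=J(b^-).
\end{equation}
In this section, $U^\pm$ range over a compact set of states. Also $\p$ ranges over a compact set of parameters with $m,\kappa>0$, each of which has a rest state. All constants depend only on these sets, and not on $L$ or on the solution. Our goal is the following estimate.

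\begin{prop}\label{apriori}
There are $c_0,C_0>0$, and $C_k>0$ for each $k\ge1$, such that every slab solution satisfies
$$
c_0\vv\le\nu\le C_0\vv,\qquad|j|\le C_0,\qquad Q^+(f,\bar f)\le C_k\vv^{-k}.
$$
\end{prop}

\subsection{Entropy and moments}

If $\phi$ is even in $v_3$, then
\begin{equation}\label{weak}
\int\phi\,Q(f,\bar f)=\pi\iint|z|\,\Delta\phi\,\bar f\bar f_*,\qquad\Delta\phi=\int_{\S^2}(\phi'+\phi'_*)d\sigma-\phi-\phi_* .
\end{equation}
Since $\dot\psi=v_3(0,-b,B_1,E_0)$, it follows from \eqref{chain} and \eqref{bc} that
\begin{equation}\label{flux}
\int v_1\psi f=J(b)\qquad\text{for all }x .
\end{equation}
In particular, with $\rho=\int f$,
\begin{equation}\label{basic}
\int v_1^2f\le P,\qquad|b|\le C,\qquad\rho\ge m^2/P .
\end{equation}

Let $d\Omega=2\pi|z|\,d\sigma dvdv_*$ and $\ell(X,Y)=(X-Y)\log(X/Y)$. Apply \eqref{chain} with $\phi=1$ and $\beta'(f)=\log(f+\eps)$. Let $\eps\to0$, using monotone convergence in the gain term. We obtain
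\begin{equation}\label{H}
\dx\SS=-D,\qquad D=\frac18\sum_{g\in\{f,\tilde f\}}\int\ell(fg_*,f'g'_*)\,d\Omega .
\end{equation}
By convexity, $\int\ell(\bar f\bar f_*,\bar f'\bar f'_*)d\Omega\le4D$. The identity \eqref{rel} at the two ends of the slab gives
\begin{equation}\label{trap}
\Psi(U^-)\ge\SS(x)\ge\Psi(U^+),\qquad\int_{-L}^LD\,dx\le C .
\end{equation}

We use the mass coordinate $y$, defined by $dy=\rho\,dx$, and the notations
$$
u=\frac1\rho\int v\bar f=\Big(\frac m\rho,u_2,0\Big),\qquad\mu_k=\int|v-u|^kf,\qquad V=\frac{\mu_1}\rho,\qquad d=\frac D\rho .
$$
A \emph{unit interval} is a subinterval of the slab whose $y$-length is at most one. A quantity is \emph{bounded in the mean} if its integral in $dy$ over every unit interval is at most $C$. By \eqref{trap}, this is true of $d$. From \eqref{flux} and \eqref{basic}, we have
\begin{equation}\label{drift}
mu_2=\kappa B_1b-\int v_1(v_2-u_2)f,\qquad|u|^2\le C(1+\mu_2).
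\end{equation}

\begin{lem}\label{mom}
For every $k\ge3$, the quantity
$$
X_k=1+\frac1\rho\iint|z|^2(|v|+|v_*|)^{k-1}\bar f\bar f_*
$$
is bounded in the mean, and
\begin{equation}\label{Xk}
\mu_{k+1}+|u|^{k-1}\mu_2+|u|^{k+1}+\int|v_1|^{k+1}f+\frac1\rho\int\vv^{k+1}f\le CX_k .
\end{equation}
\end{lem}

\begin{proof}
Jensen's inequality in $v_*$ bounds both $\mu_{k+1}$ and $\int|v-u|^2|v|^{k-1}f$ by $X_k$. This controls the first two terms of \eqref{Xk}. The third is then controlled by \eqref{drift}. The last two follow from $\rho\ge c$ and $\rho u_1^{k+1}\le C$.

For constants $0<\eta\ll\delta\ll1$ depending on $k$, define
$$
\phi(v)=\max\big\{|v|^k-\eta^{-1}|v_1||v|^{k-1},\ \delta|v|^k\big\}.
$$
We claim that
\begin{equation}\label{Pov}
|z|\Delta\phi\le-c|z|^2(|v|+|v_*|)^{k-1}+C(v_1^2+v_{*1}^2)\min(|v|,|v_*|)^{k-1}.
\end{equation}
By homogeneity, assume $|v|+|v_*|=1$. On the unit ball, $\phi\le\delta|v|^k+1_{\{|v_1|\le\eta\}}$. For given $v,v_*$, the component $v_1'$ is uniformly distributed on an interval of length $|z|$.

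If $v_*=0$, then $|v'|^2$ is uniformly distributed on $[0,1]$. Thus
$$
\Delta\phi\le\frac{4\delta}{k+2}+4\eta-\delta<0 .
$$
Next, let $v_1=v_{*1}=0$, so that $\phi=|\cdot|^k$ at $v$ and $v_*$. If $|z|\le\eps_0\le1/8$, then $|v'|\ge1/4$. With probability $1/2$ we have $|v_1'|\ge|z|/4$, and then $|v'|^k-\phi(v')\ge4^{-k-1}|z|$. Also $\Delta|v|^k\le C|z|^2$ by Taylor's formula. Hence $\Delta\phi\le-c|z|$ if $\eps_0$ is small in terms of $k$ alone. If $|z|\ge\eps_0$, then
$$
\Delta\phi\le2\delta+4\eta/\eps_0-2^{1-k}<0
$$
for small $\delta$ and $\eta$. Now fix $\delta$ and $\eta$. The function $\Delta\phi$ is locally Lipschitz in $(v,v_*)$. So there is $\eps_1>0$ such that $\Delta\phi\le-c|z|$ whenever $\min(|v|,|v_*|)\le\eps_1$ or $|v_1|+|v_{*1}|\le\eps_1|z|$. In the remaining case, $|\Delta\phi|\le C|z|$, and the last term of \eqref{Pov} dominates $|z|^2$. This proves \eqref{Pov}.

Let $\Phi=\int v_1\phi f$. By \eqref{chain}, \eqref{weak}, \eqref{Pov} and \eqref{Xk},
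$$
\dy\Phi\le-c(X_k-1)+\frac C\rho\int\vv^kf\le-cX_k+CX_k^{k/(k+1)}\le-\frac c2X_k+C .
$$
Moreover, $\Phi=m\phi(u)+\int v_1(\phi-\phi(u))f$. Thus \eqref{basic} and \eqref{Xk} give
$$
|\Phi|\le C|u|^k+C|u|^{k-1}\sqrt{\mu_2}+C\int|v_1||v-u|^kf\le CX_k .
$$
Multiply the differential inequality by $e^{-\eps|y-y_0|}$ with $\eps$ small, and integrate over the slab. Since $\phi\ge0$, the inflow data give $\Phi(-L)\le C$ and $-\Phi(L)\le C$. We obtain $\int e^{-\eps|y-y_0|}X_k\,dy\le C$ for every $y_0$, which proves the lemma.
\end{proof}

\subsection{Cold layers}

Set $\Pi=\int v_1v_3f$ and $\Theta=\sqrt{d\mu_3}$.

\begin{lem}\label{diss}
At a.e. point of the slab,
\begin{gather}
\Big|\int v_1(v_2-u_2)f\Big|+\Big|\Pi-\frac{mj}\rho\Big|+\frac1\rho\Big|\int v_3Q(f,\bar f)\Big|\le C\Theta,\label{stress}\\
\mu_2\le C(1+\Theta),\qquad\mu_2\le C(1+d+\mu_4).\label{mu2}
\end{gather}
For every $\eps>0$, there is $K_\eps$ such that
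\begin{equation}\label{mu3}
\mu_3\le K_\eps/\rho+\eps(1+d+\mu_4).
\end{equation}
\end{lem}

\begin{proof}
Let $g\in\{f,\tilde f\}$ and $|\chi|\le C|z|$. Since $(X-Y)^2\le(X+Y)\ell(X,Y)$, the Cauchy-Schwarz inequality gives
$$
\Big|\int\chi\,(fg_*-f'g'_*)\,d\Omega\Big|\le C\sqrt D\Big(\iint|z|^3fg_*\Big)^{1/2}\le C\rho\Theta .
$$
The choice $\chi=v_3'-v_3$ bounds the last term in \eqref{stress}. If $H$ is a harmonic quadratic form, it has mean zero on spheres, so that $\int H(z)|z|^{-1}f'g'_*d\Omega=0$. Thus $|\iint H(z)fg_*|\le C\rho\Theta$. The forms $z_1z_2$ and $z_1z_3$ with $g=f$ give the rest of \eqref{stress}. The form $|z|^2-3z_1^2$, summed over both $g$, gives $\mu_2\le3P+C\Theta$. The second bound in \eqref{mu2} follows from $\mu_3\le\mu_2+\mu_4$.

By Jensen's inequality, $\rho\mu_3\le\iint|z|^3\bar f\bar f_*$. The pairs with $|z|\le\delta$ or $|z|\ge1/\delta$ contribute at most $C\delta\rho(\mu_2+\mu_4)$. For any other pair, the event $|v_1'|,|v'_{*1}|\ge\delta/8$ has $\sigma$-probability at least $1/2$. Let $\mathcal A$ be the set of all these triples $(v,v_*,\sigma)$. By \eqref{basic}, $\int_{\mathcal A}\bar f'\bar f'_*d\Omega\le C_\delta$. For $\Lambda\ge2$, we have $X\le\Lambda Y+2\ell(X,Y)/\log\Lambda$. So the other pairs contribute at most
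$$
C\delta^{-2}\int_{\mathcal A}\bar f\bar f_*\,d\Omega\le C_\delta\Lambda+\frac{C_\delta D}{\log\Lambda}.
$$
Taking $\delta$ small and then $\Lambda$ large proves \eqref{mu3}.
\end{proof}

\begin{lem}\label{dense}
For every $\eps>0$, there is $R$ such that $\{\rho>R\}$ has $y$-measure at most $\eps$ in every unit interval.
\end{lem}

\begin{proof}
Suppose not. After translation and extraction, there are slab solutions indexed by $n$, with convergent parameters, and a fixed $y$-interval $I$ in which $\{\rho_n>n\}$ has measure at least $\eps/2$. By Lemma \ref{mom} and \eqref{mu3}, the functions $\mu_3$ are uniformly integrable on $I$. So are the functions $\Theta$, by the Cauchy-Schwarz inequality, and the functions $u_2$, which are bounded in $L^4(I)$.

Let $h=\int|v_1|^3f$. H\"older's inequality gives
\begin{equation}\label{hh}
m^3/\rho^2\le h\le C(\mu_3+\rho^{-2}).
\end{equation}
Apply \eqref{chain} with $\phi=v_1|v_1|$, for which $|\Delta\phi|\le C|z|^2$, and with $\phi=v_3$. By Lemma \ref{diss} and \eqref{bc},
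\begin{gather}
|\dy h|\le C(1+\Theta+\mu_3),\qquad\kappa|\dy b|=|j|/\rho\le(\mu_3/\rho)^{1/3},\notag\\
\dy\Pi=E_0+bm/\rho-B_1u_2+O(\Theta).\label{Ohm}
\end{gather}
Thus $h,b,\Pi$ are bounded in $L^1(I)$ and have uniformly integrable derivatives. Along a subsequence, they converge uniformly to absolutely continuous functions $h_\infty,b_\infty,\Pi_\infty$, and their derivatives converge weakly in $L^1(I)$.

By \eqref{hh} and \eqref{mu3}, the integral of $h_n$ over $\{\rho_n>n\}$ tends to zero. Hence the set $\mathcal Z=\{h_\infty=0\}$ has measure at least $\eps/2$. By \eqref{hh}, $\rho_n\to\infty$ uniformly on $\mathcal Z$. Then \eqref{mu3} shows that $\mu_3\to0$ and $\Theta\to0$ in $L^1(\mathcal Z)$. By \eqref{stress} and \eqref{drift},
$$
\Pi\to0,\qquad u_2\to w:=\kappa B_1b_\infty/m\qquad\text{in }L^1(\mathcal Z).
$$
So $\Pi_\infty=0$ on $\mathcal Z$, and therefore $\dy\Pi_\infty=0$ a.e. on $\mathcal Z$. Passing to the limit in \eqref{Ohm}, we find that $E_0=B_1w$ a.e. on $\mathcal Z$.

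For any real number $w'$, the identity \eqref{flux} gives
\begin{equation}\label{en}
\frac12\int v_1|v-w'\mathbf e_2|^2f=\E+\frac m2w'^2+\kappa b(E_0-B_1w').
\end{equation}
For $w'=u_2$, the left side is $O(\mu_3+\rho^{-2})$, which tends to zero in $L^1(\mathcal Z)$. Thus there is a point of $\mathcal Z$ where $E_0=B_1w$ and $\E+\frac m2w^2=0$. But \eqref{en} also holds for the Maxwellian of a rest state of the limit parameters. With $w'=w$, it gives
$$
\E+\tfrac m2w^2=\tfrac m2\big(u_1^2+(u_2-w)^2+5T\big)>0 ,
$$
which is a contradiction.
\end{proof}

\begin{lem}\label{cold}
For every $\eps>0$, there is $K$ such that $\rho\le K$ and $V\ge1/K$ outside a set of $y$-measure at most $\eps$ in every unit interval.
\end{lem}

\begin{proof}
By Lemmas \ref{mom} and \ref{dense} and Chebyshev's inequality, it suffices to bound $V$ from below at a point where $\rho+d+\mu_4+|u|\le K_1$. The constants in this proof may depend on $K_1$. Suppose that $V$ is small. The ball $\mathcal B=\{|v-u|\le4V\}$ carries mass at least $3\rho/4$, and $v_1\ge u_1/2$ on it. Let $N$ be a median of $f$ with respect to the measure $f\,dv$ on $\mathcal B$. Then $N\ge cV^{-3}$, and the set $\mathcal B_0=\{v\in\mathcal B:1\le f\le N\}$ carries mass at least $\rho/4$. Since $-f\log f\le|v|^2f+e^{-|v|^2}$,
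\begin{equation}\label{fw}
\int_{v_1>0}v_1f\log f\ge\frac{3m}{16}\log N-C .
\end{equation}

Now fix $v$ with $v_1<0$ and $f(v)>N^4$. For fixed $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective on $\{|z\cdot\sigma|\le|z|/2\}$. Their Jacobians there are $\frac18(1\mp z\cdot\sigma/|z|)\ge\frac1{16}$. The pairs $(v_*,\sigma)$ with $v_*\in\mathcal B_0$ and $|z\cdot\sigma|\le|z|/2$ have measure at least $\rho/8$ with respect to $f_*dv_*d\sigma$. Those among them with $\max(f',f'_*)>512N$ have measure at most
$$
32N\,|\{f>512N\}|\le\rho/16 .
$$
For the others, $ff_*/(f'f'_*)\ge f^{1/4}\ge2$ and $|z|\ge|v_1|$. Hence, by \eqref{H},
$$
\int_{v_1<0,\ f>N^4}|v_1|f\log f\le CD/\rho\le C .
$$
Since $|v_1|\le|v-u|$ for $v_1<0$, we also have
$$
\int_{v_1<0,\ f\le N^4}|v_1|f\log f\le4\rho V\log N .
$$
Together with \eqref{fw}, this gives $\SS\ge(\frac{3m}{16}-4\rho V)\log N-C$. For small $V$, this contradicts \eqref{trap}.
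\end{proof}

\subsection{The pointwise estimates}

Jensen's inequality and the triangle inequality give $\nu\ge\rho|v-u|$ and $\nu\ge\rho V-\rho|v-u|$. Thus
\begin{equation}\label{nu}
\nu\ge c\rho(V+|v-u|),\qquad|\rho v_1-m|\le\nu .
\end{equation}
The next lemma turns the bounds in measure into a pointwise bound.

\begin{lem}\label{Z}
The quantity $Z=\rho^5V^{-11}$ satisfies $Z\le C$ in the whole slab.
\end{lem}

\begin{proof}
\emph{Step 1: the source term.} Let $g=f^5$ and $S=\nu^{-4}Q^+(f,\bar f)^5$. By Young's inequality,
$$
\T g+\nu g\le S,\qquad|\T g|\le C(S+\nu g).
$$
Put $t_0^4=\rho^{-1}\int g$ and $N=\rho V^{-3}$. By \eqref{nu}, $\int\nu^{-4}\le C\rho^{-4}V^{-1}$ and $\int\nu g\ge c\rho^2Vt_0^4$. By Lemma \ref{gain}(1) and \eqref{Lor}, $Q^+(f,\bar f)\le C\rho^{4/3}t_0^{2/3}$. Since $Z=\rho VN^4$, it follows that
\begin{equation}\label{Sg}
\int S\le C\rho^2VN^{2/3}t_0^{10/3}\le\frac14\int\nu g+C\rho Z .
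\end{equation}

\emph{Step 2: localization.} Cut the slab into intervals of $y$-length one and at most one shorter interval. By Lemma \ref{cold} and \eqref{nu}, each full interval has a subset of measure exactly $1/2$ on which $\nu\ge c_1$ for all $v$. Call these subsets good. For a small $\delta>0$, let $\omega(y)$ vanish at the left end of the slab, and have derivative $\delta$ on the good sets and $-\delta$ elsewhere. Then $|\omega|\le\delta$.

Fix a point $y_0$, with position $x_0$, and set
$$
\theta=e^{\omega(y)-\delta|y-y_0|/2},\qquad\varkappa=\dy\log\theta,\qquad\mathcal I=1+\int\theta Z\,dy .
$$
We have $|\varkappa|\le2\delta$ everywhere, and $\varkappa\le-\delta/2$ off the good sets. If $\delta\le1/8$ and $8m\delta\le c_1$, then \eqref{nu} gives
$$
\tfrac34\nu-\rho v_1\varkappa\ge\tfrac12\nu-m\varkappa\ge c(1+\nu)
$$
both on and off the good sets. By \eqref{chain} and \eqref{Sg},
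$$
\dx\Big(\theta\int v_1g\Big)+c\,\theta\int(1+\nu)g\le C\theta\rho Z .
$$
We integrate in $x$ and use the inflow data and \eqref{Sg} to get
\begin{equation}\label{L5}
\int_{-L}^L\theta\int\big((1+\nu)g+S\big)\,dx+\sum_{x=\pm L}\theta\int|v_1|g\le C\mathcal I .
\end{equation}
Consequently, for every $C^1$ function $\chi(v)$ with $|\chi|\le2$ and bounded gradient,
\begin{equation}\label{mult}
\dx\Big(\theta\int v_1\chi g\Big)=\theta\int\dot\chi g+\mathcal Q_\chi,\qquad\int_{-L}^L|\mathcal Q_\chi|\,dx\le C\mathcal I ,
\end{equation}
where $C$ does not depend on $\chi$.

\emph{Step 3: the multipliers.} Let $\eta=V(x_0)$ and
$$
\zeta=E_0-B_1v_2,\qquad r_1^2=v_1^2+\eta^2,\qquad r^2=r_1^2+v_3^2 .
$$
Then $\dot v_1=-bv_3$, $\dot v_3=\zeta+bv_1$, $\dot\zeta=-B_1^2v_3$ and $\dot r=v_3\zeta/r$. Define
$$
\chi_1=\frac{v_1}r,\qquad\chi_2=\frac\zeta{\sqrt{\zeta^2+r^2}}\,\arctan\frac{v_3}{r_1}.
$$
A direct computation gives
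$$
\dot\chi_1=-\frac{bv_3}r-\frac{v_1v_3\zeta}{r^3},\qquad\F\cdot\nabla_v\arctan\frac{v_3}{r_1}=\frac{r_1\zeta}{r^2}+\frac{bv_1}{r_1}.
$$
The derivative along $\F$ of the first factor of $\chi_2$ is at most $(|\dot\zeta|+|\dot r|)/\sqrt{\zeta^2+r^2}\le C$ in modulus. Also $\zeta^2/\sqrt{\zeta^2+r^2}\ge|\zeta|-r$. Therefore, with $C$ independent of $\eta$,
$$
|\dot\chi_1|\le\frac{r_1|\zeta|}{r^2}+C\le\dot\chi_2+C .
$$
Integrate \eqref{mult} with $\chi=\chi_2$ over the slab. By \eqref{L5}, we obtain $\int\theta\int|\dot\chi_1|g\,dx\le C\mathcal I$. Then integrate \eqref{mult} with $\chi=\chi_1$ from $-L$ to $x_0$. This gives
\begin{equation}\label{trace}
\int\frac{v_1^2}r\,f^5(x_0,v)\,dv\le C\mathcal I .
\end{equation}

\emph{Step 4: conclusion.} At $x_0$, the ball $\mathcal B=\{|v-u|\le2V\}$ carries at least half of the mass. On it $r\le|v_1|+3V$, because $u_3=0$. Hence $\int_{\mathcal B}(r/v_1^2)^{1/4}\le CV^{11/4}$. By H\"older's inequality and \eqref{trace}, $\rho^5\le CV^{11}\mathcal I$ at $x_0$. In other words,
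$$
Z(y_0)\le C+C\int e^{-\delta|y-y_0|/2}Z(y)\,dy .
$$
The supremum $Z^*$ of $Z$ is finite, since $f$ has a Gaussian bound and $\rho\ge c$. By Lemma \ref{cold}, $Z\le C_\eps$ outside a set of measure $\eps$ in every unit interval. Thus $Z^*\le C+CC_\eps+C\eps Z^*$. Taking $\eps$ small proves the lemma.
\end{proof}

\begin{proof}[\underline{\textbf{Proof of Proposition \ref{apriori}}}]
By Lemma \ref{Z} and \eqref{basic}, we have $V\ge c$ and $\rho V^{-3}=(Z/V^4)^{1/5}\le C$. Lemma \ref{gain}(1), \eqref{Lor} and \eqref{nu} then give
$$
Q^+(f,\bar f)/\nu\le C(\rho V^{-3})^{1/3}(\sup f)^{2/3}\le C(\sup f)^{2/3}.
$$
By \eqref{Duh}, $\sup f\le C+C(\sup f)^{2/3}$. Hence $f\le C$.

Next, let $\phi=\max(v_1,0)\vv^{k-1}$ with $k\ge3$, and $\Phi=\int v_1\phi f$. By \eqref{chain}, \eqref{weak} and \eqref{Xk},
$$
0\le\Phi\le CX_k,\qquad|\dy\Phi|\le C(\mu_2+X_k).
$$
Both right sides are bounded in the mean, by Lemma \ref{mom} and \eqref{mu2}. Also $\Phi(-L)\le C$. To the left of any point, there is either a full unit interval or the end of the slab within $y$-distance one. So $\Phi\le C$ everywhere. The same argument applies to $v_1<0$. Thus $\int v_1^2\vv^kf\le C_k$ for all $k$ and $x$. It follows that
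$$
\int\vv^kf\le C\int_{|v_1|\le\vv^{-k-3}}\vv^k\,dv+\int v_1^2\vv^{3k+6}f\le C_k .
$$
This bounds $\rho$, $u$, $j$ and $\nu/\vv$ from above, and \eqref{nu} gives $\nu\ge c_0\vv$. Finally, $\vv\le\langle v'\rangle\langle v'_*\rangle$, and $\vv^kf$ is bounded in $L^1\cap L^5$. By Lemma \ref{gain}(1) and \eqref{Lor},
$$
\vv^kQ^+(f,\bar f)\le Q^+(\vv^kf,\vv^k\bar f)\le C_k .
$$
The proof is complete.
\end{proof}

\section{The nonlinear system}\label{sec5}

Fix a shock as in Theorem \ref{thm1}, with parameters $\p_0$, and the families $U^\pm(\xi)$ of Lemma \ref{link}. By Lemma \ref{rest}(2), every $\p$ in a compact neighborhood of $\p_0$ has a rest state. So Proposition \ref{apriori} holds uniformly there. After adjusting the constants, its conclusion also holds for the functions $f^0$.

\subsection{The slab problem}

\begin{prop}\label{slab}
Let $\gamma$ be as in Lemma \ref{link}, and let $\p$ be so close to $\p_0$ that (b) and (c) hold. For every $L>0$, there is a slab solution with boundary states $U^\pm(\xi)$, $\xi\in\O$, such that
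$$
\SS(f(0))=\gamma,\qquad f\le Ae^{-a|v|^2}.
$$
The constants $A,a>0$ are independent of $L$, $\gamma$ and $\p$.
\end{prop}

\begin{proof}
We use the weights
$$
w_0=(R_1^2+|v|^2)^{-k/2},\qquad w=w_0e^{-a|v|^2},
$$
and put $A=4\Lambda/c_0$. The constants are chosen in the following order. First take $k\ge5$ with $c_0k\ge400(C_0+2)$. Take $R_1\ge1$ large and $a_1>0$ small, so that $|E_0|(kR_1^{-2}+2a_1)\le c_0/4$ and $4a_1T^\pm\le1$. Take $\Lambda$ so large that
$$
M^\pm\le Aw_0e^{-a_1|v|^2},\qquad C_k\vv^{-k}\le\tfrac14\Lambda\vv w_0 .
$$
Take $R_0$ as in Lemma \ref{gain}(3) with $\rho_1=C_0+2$, and so large that $w_0\ge\frac12|v|^{-k}$ for $|v|\ge R_0$. Finally, take $0<a\le a_1$ with $e^{aR_0^2}\le2$ and $A\int(w_0-w)\le1$.

Consider the Banach space of triples
$$
Y=(q,n,j)\in C([-1,1];C_0(\R^3)\times C_b(\R^3)\times\R).
$$
Let $\mathcal U$ be the bounded, open and convex subset defined by
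$$
\begin{gathered}
\sup|q|<C_k+1,\qquad q<\Lambda\vv w\ \ \text{for }|v|\le R_0,\\
c_0/2<\inf n\le\sup n<C_0+1,\qquad\sup|j|<C_0+1 .
\end{gathered}
$$
Given $L\ge0$, $Y\in\overline{\mathcal U}$ and $\xi\in\overline\O$, regard $Y$ as a function of $x/L$, and put $b(x)=b^-+\kappa^{-1}\int_{-L}^xj$. Let $f$ be the solution \eqref{Duh} of
$$
\T f+\vv nf=\min\{\max(q,0),\Lambda\vv w\}
$$
on $[-L,L]$, with inflow $M^\pm$. For $L=0$, this means $f=f^0$. Since $\F\cdot v=E_0v_3$, we have $|\dot w|\le\frac{c_0}4\vv w$. So $Aw$ is a supersolution, and $0\le f\le Aw$. Define
\begin{align*}
K_L(Y,\xi)&=\big(Q^+(f,\bar f),\ \nu(f)/\vv,\ \textstyle\int v_3f\big),\quad\text{as a function of }x/L,\\
G_L(Y,\xi)&=\Big(\int v_1\psi f(-L)-J(b^-),\ b(L)-b^+,\ \SS(f(0))-\gamma\Big).
\end{align*}
By Lemmas \ref{lin} and \ref{gain}(2), these maps are continuous in $(L,Y,\xi)$, including at $L=0$. For $\varphi\in C^1_c(\{v_1\ne0\})$, the identity \eqref{chain} with $\phi=\varphi/v_1$ gives
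\begin{equation}\label{equi}
\Big|\dx\int\varphi f\Big|\le C_\varphi .
\end{equation}
So for bounded $L$, the functions $f$ are equicontinuous in $x/L$ with values in the weak-$*$ topology. By Lemma \ref{gain}(2) and the Arzel\`a-Ascoli theorem, $K_L$ has precompact range. Thus
$$
(Y,\xi)\mapsto\big(Y-K_L(Y,\xi),\ G_L(Y,\xi)\big)
$$
is a homotopy of compact perturbations of the identity on $\overline{\mathcal U}\times\overline\O$.

Let $(Y,\xi)$ be a zero. Letting $|v|\to\infty$ in $n=\nu(f)/\vv$, we get $\rho\le C_0+1$. The function $f_a=e^{a|v|^2}f\le Aw_0$ then has mass at most $C_0+2$. By the conservation of energy in collisions and Lemma \ref{gain}(3), for $|v|\ge R_0$,
$$
e^{a|v|^2}q\le Q^+(f_a,\bar f_a)\le50k^{-1}(C_0+2)A|v|^{1-k}\le\Lambda\vv w_0 .
$$
Hence $0\le q\le\Lambda\vv w$ for all $v$, and the truncation is inactive. So $(f,b)$ is a slab solution if $L>0$. By Proposition \ref{apriori} and the choice of constants, $Y\in\mathcal U$. By \eqref{trap}, or \eqref{two} if $L=0$, and Lemma \ref{link}(b), $\xi\in\O$. Therefore the Leray-Schauder degree on $\mathcal U\times\O$ is defined and independent of $L$.

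At $L=0$, the maps $K_0$ and $G_0$ do not depend on $Y$, and $K_0$ takes its values in the convex set $\mathcal U$. Deforming $K_0$ to a constant, we see that the degree is $\deg(G_0,\O,0)=\pm1$. This proves the proposition.
\end{proof}

\subsection{The shock profile}

\begin{lem}\label{comp}
Consider a sequence of translates of solutions from Proposition \ref{slab}, on intervals converging to an interval $I$ of positive length. A subsequence converges, in the sense of Lemma \ref{lin}, to a solution of \eqref{TW} on $I$. The limit has the same bounds and satisfies \eqref{flux} and \eqref{H}, and $\SS$ converges pointwise. The same holds for sequences of translates of such limits.

If $\SS$ is constant on an interval of positive length, then the solution there equals $(M_U,b)$ for a single rest state $U$.
\end{lem}

\begin{proof}
By \eqref{equi} and Lemma \ref{gain}(2), the coefficients $Q^+$, $\nu$, $j$ and $b$ converge locally uniformly along a subsequence. We may assume that the parameters and boundary states converge too. Lemma \ref{lin} and dominated convergence give the first part, and \eqref{H} follows for the limit as before.

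If $\SS$ is constant, then $D=0$ a.e. The term with $g=f$ in \eqref{H} shows that $f$ is a Maxwellian in $v$. The term with $g=\tilde f$ shows that its mean velocity has third component zero. By continuity in $L^1_v$, this holds for all $x$. Then $j=0$, $Q(f,\bar f)=0$, and
$$
v_1\dx f-\frac{v_3}T(E_0+u_1b-B_1u_2)f=0 .
$$
The parts which are even and odd in $v_3$ vanish separately. So $f$ and $b$ are constant, and $E_0=B_1u_2-u_1b$. Together with \eqref{flux}, this is \eqref{RH}.
\end{proof}

In the switch cases, there are two rest states at the level of one end state. The next lemma selects the correct one.

\begin{lem}\label{mirror}
In the switch-on case, $\gamma$ and a neighborhood of $\p_0$ can be chosen so that all solutions of Proposition \ref{slab} with $L\ge1$ satisfy $b>-b^r/2$ on $[0,L]$. In the switch-off case, they can be chosen so that $b>-b^l/2$ on $[-L,0]$.
\end{lem}

\begin{proof}
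Consider the switch-on case, and suppose that the claim fails. Since $b(L)\ge0$ by Lemma \ref{link}(d), there are solutions with $\gamma_n\to\Psi^r$ and $\p_n\to\p_0$, and points $x_n\in[0,L_n]$ where $b_n(x_n)=-b^r/2$. By \eqref{H}, \eqref{trap} and Lemma \ref{link}(a),
$$
\gamma_n\ge\SS\ge\Psi^r-o(1)\qquad\text{on }[0,L_n].
$$
Apply Lemma \ref{comp} to the translates by $x_n$. On an interval of length one containing the origin, the limit is a rest state for $\p_0$ with $\Psi=\Psi^r$ and $b=-b^r/2$. This contradicts Lemma \ref{rest}(2). The switch-off case is the same, with the two sides interchanged.
\end{proof}

\begin{proof}[\underline{\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}}}]
Fix $\gamma$ as in Lemma \ref{link}, and in the switch cases also as in Lemma \ref{mirror}. Let $\p$ be close to $\p_0$. Letting $L\to\infty$ in Proposition \ref{slab}, we obtain from Lemma \ref{comp} a solution $(f,b)$ of \eqref{TW} on $\R$. It satisfies $f\le Ae^{-a|v|^2}$ and $\SS(0)=\gamma$. By Lemma \ref{lin} and \eqref{Duh}, $f$ is continuous and is $C^1$ along the characteristics. Since $j$ is continuous, $b\in C^1$.

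The function $\SS$ is monotone and bounded. By Lemma \ref{comp}, every limit point of $(f(x),b(x))$ as $x\to\infty$ is a rest state, with locally uniform convergence in $v$. The set of limit points in $L^1_v\times\R$ is connected, and there are finitely many rest states. So the solution converges to a rest state $U^{+\infty}$. In the same way, it converges to a rest state $U^{-\infty}$ as $x\to-\infty$. By the Gaussian bound, the convergence holds in the norm of \eqref{main2} with $a/2$ in place of $a$. We rename $a/2$ as $a$.

We now identify the limits. By \eqref{trap} and Lemma \ref{link}(a),
$$
\Psi^l+o(1)\ge\Psi(U^{-\infty})\ge\gamma\ge\Psi(U^{+\infty})\ge\Psi^r-o(1),
$$
where $o(1)$ vanishes for $\p=\p_0$ and tends to zero as $\p\to\p_0$. If $\p=\p_0$, then Lemmas \ref{rest}(2) and \ref{mirror} give $U^{-\infty}=U^l$ and $U^{+\infty}=U^r$. For general $\p$, the states $U^{\pm\infty}$ lie in a fixed compact set, because of \eqref{basic} and the Gaussian bound. The same lemmas show that $U^{-\infty}\to U^l$ and $U^{+\infty}\to U^r$ as $\p\to\p_0$. By nondegeneracy, each $\p$ near $\p_0$ has exactly one rest state near $U^l$ and exactly one near $U^r$. So every shock close to $(U^l,U^r)$ is the pair $(U^{-\infty},U^{+\infty})$ for its own parameters.

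Next, we show that $f>0$. Fix $x$. Since $\rho>0$, the function $f(x,\cdot)$ is positive on some ball of radius $r$. By \eqref{Carl}, $Q^+(f,\bar f)\ge\frac12Q^+(f,f)>0$ on the concentric ball of radius $\sqrt2\,r$. As $Q^+$ is continuous, \eqref{Duh} shows that $f(x,\cdot)>0$ on this larger ball. Iterating, we get \eqref{main1}.

It remains to find intermediate shocks near a switch shock. Change $E_0$ from zero to a small positive value, and keep the other parameters fixed. Both end states persist by nondegeneracy, and each satisfies $(\tau-u_A)b=-E_0$. In the switch-on case, $b^r>0$ and $\tau^l>u_A$, so that $\tau^r<u_A$ and $b^l<0$. In the switch-off case, take $E_0$ small and negative instead. Then $b^l>0$ and $\tau^r<u_A$ give $\tau^l>u_A$ and $b^r<0$. In both cases the shock is intermediate. This completes the proof of Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\end{document}
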